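\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{que}[thm]{Question}

\begin{document}

\title[Entropy expansiveness without conjugate points]{Entropy expansiveness for geodesic flows without conjugate points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the geodesic flow of every closed manifold without conjugate points is entropy expansive, in any dimension and with no further geometric hypothesis. When the fundamental group is Gromov hyperbolic, the same method shows that the measure of maximal entropy is unique as soon as one such measure gives positive mass to the expansive vectors.
\end{abstract}

\maketitle

\section{Introduction}

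In negative curvature, two geodesics that stay close for all time coincide. Much of the ergodic theory of these geodesic flows rests on this fact. It fails for metrics that merely have no conjugate points, where whole families of geodesics can travel together. In this paper we ask whether such a family can carry entropy.

A dynamical system is {\it entropy expansive}, or {\it $h$-expansive}, if for some $\epsilon>0$ the orbits that remain $\epsilon$-close to any given orbit form a set of zero entropy \cite{Bow}. Throughout, $M$ is a closed connected manifold of dimension $d\ge2$ with a Riemannian metric of class $C^{2+\alpha}$, $0<\alpha<1$. We write $X$ for its universal cover, $\Gamma$ for its fundamental group, and $f$ for the time-one map of the geodesic flow on the unit tangent bundles $SM$ and $SX$. The other notions used here are recalled in Section~\ref{s.background}.

\subsection{Entropy expansiveness}
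Our starting point is a result for diffeomorphisms.

\begin{thm}[D\'{\i}az and Fisher \cite{DF}]\label{t.df}
A partially hyperbolic diffeomorphism whose center bundle has dimension one is asymptotically $h$-expansive.
\end{thm}

See \cite{DFPV,LVY} for extensions. The proof has two steps. First, the orbits that follow a given one are confined, up to contracted directions, to a center curve whose iterates have bounded length. Second, such a curve has spanning sets of subexponential size.

For geodesic flows the second step was known when the geometry supplies either some convexity or an order.

\begin{thm}[Knieper \cite{Kn}, Liu and Wang \cite{LW}]
The geodesic flow of a smooth closed manifold without conjugate points is $h$-expansive if the curvature is nonpositive, more generally if the manifold has bounded asymptote, or if it is an oriented surface.
\end{thm}

Bounded asymptote is a uniform bound on the growth of stable Jacobi fields. It does not follow from the absence of conjugate points \cite{BBB}, and neither does the flat strip theorem \cite{Burns}. To our knowledge the general case has remained open for $d\ge3$, even for $C^\infty$ metrics, where Buzzi's theorem \cite{Buz} gives only asymptotic $h$-expansiveness. Our first result settles it. We denote by $c_v$ the geodesic with initial velocity $v$.

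\begin{thma}
If $M$ has no conjugate points, then $f$ is $h$-expansive. More precisely, for all $R,\delta>0$ there is $C>0$ such that, for every $v\in SX$ and $N\ge2$, the set
$$
T_N(v,R)=\{w\in SX:\ d(c_v(i),c_w(i))\le R\ \text{ for } i=0,\dots,N\}
$$
has an $(N,\delta)$-spanning set with at most $\exp\big(CN/\sqrt{\log N}\big)$ elements.
\end{thma}

\begin{cor}\label{c.symbolic}
If $M$ has no conjugate points, then $f$ has a principal symbolic extension, and the geodesic flow has an equilibrium state for every continuous potential.
\end{cor}

For $C^\infty$ metrics the corollary already follows from \cite{Buz,BFF}. In finite regularity, Luo and Yang \cite{LY} recently proved that symbolic extensions always exist, but principal ones need not \cite{DN}.

The proof of Theorem~A resembles that of Theorem~\ref{t.df} in outline. The center curve corresponds to the family of geodesics joining two balls of fixed radius, which is parametrized by its endpoints. This family has no order, and a geodesic may be very sensitive to its endpoints. We show that, along every geodesic, exponential sensitivity is rare at some time scale. The reason is that each sensitive piece produces a small eigenvalue of the second variation, while the determinant of the second variation is bounded below.

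Counting small eigenvalues by means of a determinant is an idea from the work of Craig and Simon \cite{CS} on the density of states; it also appears in \cite{Luck}. The discrete second variation and its Riccati equation are classical for twist maps, see \cite{BM}.

The same estimate shows that the entropy of every invariant measure can be computed in the fundamental group (Proposition~\ref{p.formula}). This is a version for measures of the theorem of Freire and Ma\~n\'e \cite{FM} that the topological entropy equals the volume entropy $h_{\mathrm{vol}}$. It has the following consequence.

\begin{cor}\label{c.katok}
Let $g$ be a metric on $M$ without conjugate points and let $g_0$ be any metric on $M$. Every invariant probability $\mu$ of the geodesic flow of $g$ satisfies
$$
h_\mu(f)\le h_{\mathrm{vol}}(g_0)\int |v|_{g_0}\,d\mu(v).
$$
If $g_0$ is locally symmetric of negative curvature and $g$ is conformal to $g_0$, then the Liouville measure of $g$ has maximal entropy only when $g$ is a constant multiple of $g_0$.
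\end{cor}

This extends the conformal rigidity theorem of Katok \cite{Kat}, proved for metrics without focal points. Rigidity outside a conformal class has recently been announced in negative curvature \cite{OAI}.

\subsection{Uniqueness of the measure of maximal entropy}
A vector $v\in SX$ is {\it expansive} if every geodesic at finite Hausdorff distance from $c_v$ has the same image as $c_v$. Let $\mathcal E\subset SM$ be the projection of the set of expansive vectors. We say that {\it rays diverge} if two distinct geodesic rays of $X$ with the same origin never stay at bounded distance. This holds for surfaces without conjugate points \cite{Gr}. We know of no proof in higher dimensions.

Knieper \cite{Kn} proved uniqueness of the measure of maximal entropy for rank one manifolds of nonpositive curvature. Without a curvature condition one has the following.

\begin{thm}[Climenhaga, Knieper, and War \cite{CKW}]\label{t.ckw}
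Let $M$ be smooth and without conjugate points. Suppose that
\begin{enumerate}
\item $M$ also carries a metric of negative curvature,
\item geodesic rays have the divergence property,
\item $\Gamma$ is residually finite, and
\item every ergodic measure with entropy close enough to the topological entropy is carried by the expansive vectors.
\end{enumerate}
Then the measure of maximal entropy is unique. This applies to all surfaces of genus at least two.
\end{thm}

Variants are given in \cite{MR,Wu,Kn2}. As far as we know, they all keep hypothesis (2). Our second result removes (2) and (3), and weakens (1) and (4).

\begin{thmb}
Suppose that $M$ has no conjugate points and that $\Gamma$ is Gromov hyperbolic. The geodesic flow has exactly one measure of maximal entropy in each of the following cases:
\begin{enumerate}
\item[(a)] some measure of maximal entropy gives positive mass to $\mathcal E$;
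\item[(b)] $\mathcal E$ has non-empty interior;
\item[(c)] rays diverge, and some ergodic measure of maximal entropy has no zero Lyapunov exponent other than that of the flow direction.
\end{enumerate}
\end{thmb}

Unlike Theorem~A, this result is conditional. We do not answer the following question.

\begin{que}
If $M$ has no conjugate points and $\Gamma$ is Gromov hyperbolic, does condition {\rm (a)} always hold?
\end{que}

\section{Background}\label{s.background}

This section fixes notation and states the known results that we use.

\subsection{Entropy}
We give $SM$ and $SX$ the Sasaki distance, for which the projection to the base is $1$-Lipschitz. Let $\Lambda>1$ be a Lipschitz constant for $f$ on $SX$.

A set $A\subset Y$ is {\it $(N,\delta)$-spanning} for $Y$ if each $y\in Y$ has a point $x\in A$ with $d(f^ix,f^iy)<\delta$ for $0\le i<N$. Let $r_N(Y,\delta)$ be the least cardinality of such a set. For $v\in SM$ put
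$$
\Phi_\epsilon(v)=\{w\in SM:\ d(f^iv,f^iw)\le\epsilon\ \text{ for all } i\ge0\},
$$
and define
$$
h^*(\epsilon)=\sup_{v}\ \lim_{\delta\to0}\ \limsup_{N\to\infty}\frac1N\log r_N(\Phi_\epsilon(v),\delta).
$$
The map $f$ is {\it $h$-expansive} if $h^*(\epsilon)=0$ for some $\epsilon>0$. It is {\it asymptotically $h$-expansive} if $h^*(\epsilon)\to0$ as $\epsilon\to0$. A {\it principal symbolic extension} is a subshift that factors onto $f$ by a map preserving the entropy of all invariant measures.

\begin{thm}[\cite{Mis,BFF}]\label{t.bff}
An asymptotically $h$-expansive homeomorphism of a compact metric space has an upper semicontinuous entropy function $\mu\mapsto h_\mu$ and a principal symbolic extension.
\end{thm}

We write $H_\mu$ for the entropy of a finite partition, or of a function with finitely many values. The entropy $h_\mu(f)$ is the supremum of $h_\mu(f,\xi)$ over finite partitions with $\mu(\partial\xi)=0$.

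We also use Fano's inequality. Suppose that the atom of $\xi$ can be guessed from the atom of $\eta$ with probability of error at most $q\le1/2$. Then
\begin{equation}\label{e.fano}
H_\mu(\xi\mid\eta)\le -q\log q-(1-q)\log(1-q)+q\log\#\xi .
\end{equation}

A {\it measure of maximal entropy} is a flow-invariant probability $\mu$ with $h_\mu(f)=h_{\mathrm{top}}(f)$. The {\it volume entropy} $h_{\mathrm{vol}}$ is the exponential growth rate of the volume of balls in $X$. Manning \cite{Man} proved that $h_{\mathrm{top}}(f)\ge h_{\mathrm{vol}}$.

\subsection{Manifolds without conjugate points}\label{ss.ncp}
From now on $M$ has no conjugate points. By the Hadamard--Cartan theorem, $(x,w)\mapsto(x,\exp_xw)$ is a diffeomorphism from $TX$ to $X\times X$. It has the regularity of the geodesic flow, namely $C^{1+\alpha}$. Thus two points of $X$ are joined by exactly one geodesic, and all geodesics of $X$ are minimizing.

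Put $L(x,y)=\frac12d(x,y)^2$. Its gradient in $x$ is $-\exp_x^{-1}y$, and symmetrically in $y$. Hence $L$ is $C^{2+\alpha}$ and its mixed second derivative is invertible. It also follows that $(y_0,\dots,y_n)$ is a critical point of $\sum L(y_i,y_{i+1})$, with $y_0$ and $y_n$ fixed, if and only if $y_i=c(i)$ for a geodesic $c$ of constant speed.

\subsection{Hyperbolic fundamental groups}\label{ss.hyp}
This subsection is used only for Theorem~B. Suppose that $\Gamma$ is Gromov hyperbolic. It is non-elementary, because $M$ is closed, aspherical, and of dimension at least two. So $h=h_{\mathrm{vol}}$ is positive.

The space $X$ is Gromov hyperbolic, with compact metrizable boundary $\partial X$. Each $v\in SX$ has endpoints $(v^-,v^+)$ in the set $\partial^2X$ of pairs of distinct boundary points. The endpoint map is continuous and onto. Two geodesics are at finite Hausdorff distance exactly when they have the same set of endpoints.

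Fix $o\in X$. The {\it shadow} $\mathcal O_r(x)$ is the set of endpoints of the rays from $o$ that meet the ball $B(x,r)$.

\begin{thm}[Coornaert \cite{Coo}; Bader and Furman \cite{BF}, see also \cite{CDST}]\label{t.ps}
There is a $\Gamma$-quasi-invariant probability $m$ of full support on $\partial X$ with the following properties.
\begin{enumerate}
\item For every large $r$ there is $c>0$ such that $m(\mathcal O_r(\gamma o))\ge c\,e^{-h\,d(o,\gamma o)}$ for all $\gamma\in\Gamma$.
\item The action of $\Gamma$ on $(\partial^2X,m\times m)$ is ergodic.
\end{enumerate}
Moreover, $\#\{\gamma:\ d(o,\gamma o)\le t\}=O(e^{ht})$.
\end{thm}

\section{Geodesics that travel together}\label{s.A}

Here we prove Theorem~A. We first bound the number of small eigenvalues of the second variation. We then show that a segment with no very small eigenvalue is determined, to high precision, by approximate endpoints.

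\subsection{The second variation}
Let $\psi_x:T_xX\to X$ be the exponential map of an auxiliary $C^\infty$ metric lifted from $M$. We use it as a chart on a ball of fixed small radius. For $v\in SX$ and $n\ge2$, put $x_i=c_v(i)$ and
$$
\mathcal A(z_0,\dots,z_n)=\sum_{i=0}^{n-1}L\big(\psi_{x_i}(z_i),\psi_{x_{i+1}}(z_{i+1})\big),\qquad z_i\in T_{x_i}X.
$$
Since $M$ is compact, the summands have uniformly bounded $C^{2+\alpha}$ norm.

Let $Q_n(v)$ be the Hessian of $\mathcal A$ at $0$ in the interior variables $z_1,\dots,z_{n-1}$. It is symmetric and block tridiagonal. Denote its diagonal blocks by $A_i$ and its block in position $(i,i+1)$ by $B_i$. These blocks do not depend on $n$. By compactness there is $C_0\ge1$ with
\begin{equation}\label{e.blocks}
\|A_i\|,\ \|B_i\|,\ \|B_i^{-1}\|\le C_0 .
\end{equation}
In particular $\|Q_n(v)\|\le3C_0$. Here and below we use the Euclidean norm on the direct sum of the tangent spaces.

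\begin{lem}\label{l.det}
The matrix $Q_N(v)$ is positive definite. There is $C_1$, independent of $v$ and $N$, such that its eigenvalues $\lambda_j$ satisfy
$$
\sum_j\log^+(1/\lambda_j)\le C_1N .
$$
\end{lem}

\begin{proof}
When $z_0=z_N=0$, the triangle and Cauchy--Schwarz inequalities give
$$
\mathcal A\ge \frac{d(x_0,x_N)^2}{2N}=\frac N2=\mathcal A(0).
$$
So $Q_N(v)$ is positive semidefinite for every $N$.

Let $z$ be in its kernel, and extend it by $z_N=0$. The quadratic form $Q_{N+1}(v)$ vanishes on the extended vector, which therefore lies in the kernel of $Q_{N+1}(v)$. Row $N$ gives $B_{N-1}^Tz_{N-1}=0$, so $z_{N-1}=0$. The preceding rows then give $z_{N-2}=\dots=z_1=0$. This proves the first assertion.

Block elimination gives $\det Q_N(v)=\prod_{i=1}^{N-1}\det D_i$, where
$$
D_1=A_1,\qquad D_{i+1}=A_{i+1}-B_i^TD_i^{-1}B_i .
$$
Every $D_i$, $i\ge1$, is positive definite, being a Schur complement in $Q_{i+1}(v)$. The positivity of $D_{i+1}$ implies $B_i^TD_i^{-1}B_i\le A_{i+1}$. By \eqref{e.blocks} we get $\|D_i^{-1}\|\le C_0^3$. Hence $\det Q_N(v)\ge C_0^{-3dN}$, and
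$$
\sum_j\log^+\frac1{\lambda_j}=\sum_j\log^+\lambda_j-\log\det Q_N(v)\le dN\log(3C_0^4).\qedhere
$$
\end{proof}

Given $a>0$, call $v$ {\it $(n,a)$-good} if all eigenvalues of $Q_n(v)$ are at least $e^{-an}$, and {\it $(n,a)$-bad} otherwise. This notion is $\Gamma$-invariant, so it also makes sense on $SM$. Let $b_n(v,N,a)$ be the number of integers $0\le j<\lfloor N/n\rfloor$ for which $f^{jn}v$ is $(n,a)$-bad.

\begin{lem}\label{l.bad}
For all $v$, $N\ge2$, and $a>0$,
$$
\sum_{n\ge2}b_n(v,N,a)\le \frac{C_1N}{a}.
$$
\end{lem}

\begin{proof}
Fix $n$. The matrix $Q_n(f^{jn}v)$ is the principal submatrix of $Q_N(v)$ on the indices $jn<i<(j+1)n$. For each bad $j$, take an eigenvector of this submatrix with eigenvalue less than $e^{-an}$, and extend it by zero.

Two of these index sets are at distance at least two, and $Q_N(v)$ is block tridiagonal. So the chosen vectors are orthogonal both for the scalar product and for $Q_N(v)$. By the min-max principle, $Q_N(v)$ has at least $b_n(v,N,a)$ eigenvalues less than $e^{-an}$.

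A given eigenvalue $\lambda$ is less than $e^{-an}$ for at most $a^{-1}\log^+(1/\lambda)$ positive integers $n$. Summing over $n$ and applying Lemma~\ref{l.det} gives the result.
\end{proof}

Put $\beta=2+1/\alpha$.

\begin{lem}\label{l.stable}
There are constants $C_2$ and $t_0$ with the following property. Suppose that $an\ge t_0$ and that $v\in SX$ is $(n,a)$-good. If $w\in SX$ satisfies
$$
d(c_v(0),c_w(0))\le e^{-\beta an}\quad\text{and}\quad d(c_v(n),c_w(n))\le e^{-\beta an},
$$
then $d(f^iv,f^iw)\le C_2e^{-an}$ for $i=0,\dots,n$.
\end{lem}

\begin{proof}
Write $\kappa=e^{-an}$ and $Q=Q_n(v)$, so that $\|Q^{-1}\|\le1/\kappa$. Let $z_0$ and $z_n$ be the coordinates of $c_w(0)$ and $c_w(n)$ in the charts $\psi_{x_0}$ and $\psi_{x_n}$. For $z=(z_1,\dots,z_{n-1})$, let $G(z)$ be the gradient of $\mathcal A(z_0,\cdot,z_n)$ at $z$.

Only the first and last components of $G(0)$ can be non-zero, and they are $O(\kappa^\beta)$. The matrix $DG(z)-Q$ is block tridiagonal, so its norm is at most three times the largest norm of a block. Hence there is $C\ge1$, independent of $n$ and $v$, such that
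$$
\|G(0)\|\le C\kappa^\beta,\qquad \|DG(z)-Q\|\le C(\kappa^\beta+\|z\|)^\alpha .
$$

Consider $F(z)=z-Q^{-1}G(z)$ on the closed ball of radius $\rho=2C\kappa^{\beta-1}$. For large $t_0$ this ball lies in the domain of the charts. We have $\|F(0)\|\le\rho/2$. Since $\alpha(\beta-1)=1+\alpha$, on this ball
$$
\|DF\|\le C\kappa^{-1}(3C\kappa^{\beta-1})^\alpha=C(3C)^\alpha\kappa^\alpha .
$$
This is at most $1/2$ for large $t_0$. So $F$ is a contraction of the ball into itself, and $G$ has a zero $z$ with $\|z\|\le\rho$.

By Subsection~\ref{ss.ncp}, the points $\psi_{x_i}(z_i)$ are the values at integer times of a geodesic from $c_w(0)$ to $c_w(n)$. There is only one such geodesic. Therefore $c_w(i)=\psi_{x_i}(z_i)$, and
$$
d(c_v(i),c_w(i))=O(\rho)=O(\kappa)\qquad\text{for }0\le i\le n.
$$
Finally, the velocity of a geodesic at an integer time is a uniformly Lipschitz function of its positions at that time and at an adjacent integer time. This gives the estimate in $SX$.
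\end{proof}

\subsection{Proof of Theorem~A}
Fix $R$ and $\delta$. The vectors based in a ball of radius $R$ can be partitioned into $O(\rho^{-(2d-1)})$ cells of diameter at most $\rho\le1$, and the ball itself into $O(\rho^{-d})$ such cells. These bounds do not depend on the center of the ball. For bounded $N$ they give the estimate directly, so we may assume that $N$ is large. Put
$$
a=(\log N)^{-1/2}.
$$

The sum of $1/n$ over the integers $n\in[N^{1/4},N^{1/2}]$ is at least $\frac15\log N$. So by Lemma~\ref{l.bad}, each $w\in T_N(v,R)$ has an integer $n$ in this range such that
\begin{equation}\label{e.scale}
n\,b_n(w,N,a)\le\frac{5C_1N}{a\log N}=5C_1aN .
\end{equation}
For large $N$ we also have $an\ge t_0$ and $C_2e^{-an}<\delta$.

Let $k=\lfloor N/n\rfloor$. Fix partitions as above for each ball $B(c_v(jn),R)$, at the two scales used below. We attach to $w$ a record consisting of:
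\begin{enumerate}
\item the integer $n$, and the set $J\subset\{0,\dots,k-1\}$ of indices $j$ for which $f^{jn}w$ is $(n,a)$-bad;
\item for $0\le j\le k$, the cell of diameter at most $e^{-\beta an}$ that contains the point $c_w(jn)$;
\item for $j\in J\cup\{k\}$, the cell of diameter less than $\delta\Lambda^{-n}$ that contains the vector $f^{jn}w$.
\end{enumerate}

Suppose that $w$ and $w'$ have the same record, and let $jn\le i\le(j+1)n$ with $0\le j\le k$. If $j\in J\cup\{k\}$, then $d(f^iw,f^iw')<\delta$ by (3). Otherwise the same inequality follows from (2) and Lemma~\ref{l.stable}. Thus one vector for each record gives an $(N,\delta)$-spanning set.

It remains to count the records. There are at most $N$ choices of $n$. For each of them, the logarithm of the number of choices is
\begin{itemize}
\item $O(N/n)$ in (1),
\item $O\big((k+1)(1+an)\big)=O(N/n+aN)$ in (2), and
\item $O\big((\#J+1)n\big)=O(aN+n)$ in (3), by \eqref{e.scale}.
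\end{itemize}
The constants depend only on $M$, $R$, and $\delta$. Since $n$ and $N/n$ are at most $N^{3/4}$, there are at most $e^{CaN}$ records. This is the required estimate.

To deduce $h$-expansiveness, choose $\epsilon>0$ such that distinct lifts of a vector of $SM$ are at distance greater than $(\Lambda+1)\epsilon$. Fix $v\in SM$ and a lift $\tilde v$. Each $w\in\Phi_\epsilon(v)$ has a lift $\tilde w$ with $d(\tilde v,\tilde w)\le\epsilon$.

Suppose that $d(f^i\tilde v,f^i\tilde w)\le\epsilon$. Then $f^{i+1}\tilde w$ is within $\Lambda\epsilon$ of $f^{i+1}\tilde v$. Some lift of $f^{i+1}w$ is within $\epsilon$ of $f^{i+1}\tilde v$, and by the choice of $\epsilon$ these two lifts coincide. By induction, $\tilde w\in T_N(\tilde v,\epsilon)$ for all $N$. Hence
$$
r_N(\Phi_\epsilon(v),2\delta)\le r_N(T_N(\tilde v,\epsilon),\delta)\le \exp\big(CN/\sqrt{\log N}\big),
$$
and $h^*(\epsilon)=0$. \qed

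\subsection{Proof of Corollary~\ref{c.symbolic}}
By Theorems~A and~\ref{t.bff}, $f$ has a principal symbolic extension and an upper semicontinuous entropy function. For a continuous $\varphi$, the function $h_\mu(f)+\int\varphi\,d\mu$ therefore attains its maximum on the compact set of flow-invariant probabilities. \qed

\section{Measures of maximal entropy}\label{s.B}

We proceed in three steps. First we express the entropy of any invariant measure in terms of $\Gamma$, and deduce Corollary~\ref{c.katok}. This needs no assumption on $\Gamma$. Next, for hyperbolic $\Gamma$, we describe the endpoints of the geodesics that are typical for a measure of maximal entropy. Theorem~B is then a consequence of the ergodicity of $m\times m$.

\subsection{Entropy and the fundamental group}
Fix a bounded Borel set $D\subset X$ that contains exactly one point of each $\Gamma$-orbit, with $o\in D$. For $v\in SM$, let $\tilde v$ be its lift based in $D$. For $n\in\mathbb Z$, define $\gamma_n(v)\in\Gamma$ by
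$$
c_{\tilde v}(n)\in\gamma_n(v)D .
$$
Each $\gamma_n$ takes finitely many values, and
\begin{equation}\label{e.cocycle}
\gamma_{n+k}(v)=\gamma_n(v)\,\gamma_k(f^nv),\qquad \big|\,d(o,\gamma_n(v)o)-|n|\,\big|\le2\operatorname{diam}D .
\end{equation}

\begin{prop}\label{p.formula}
For every $f$-invariant probability $\mu$,
$$
h_\mu(f)=\lim_{n\to\infty}\frac1nH_\mu(\gamma_n)=\inf_{n\ge1}\frac1nH_\mu(\gamma_n).
$$
\end{prop}

\begin{proof}
By \eqref{e.cocycle}, the sequence $H_\mu(\gamma_n)$ is subadditive. So the limit exists and equals the infimum; call it $\ell$. Since $\gamma_n$ is determined by $\gamma_1,\gamma_1\circ f,\dots,\gamma_1\circ f^{n-1}$, we have $\ell\le h_\mu(f)$.

For the converse, fix $a>0$ and a finite partition $\xi$ with $\mu(\partial\xi)=0$. Let $p_n$ be the measure of the set of $(n,a)$-bad vectors. Integrating Lemma~\ref{l.bad} gives
$$
\sum_{n\ge2}\lfloor N/n\rfloor\, p_n\le C_1N/a.
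$$
Dividing by $N$ and letting $N\to\infty$, we get $\sum p_n/n\le C_1/a$. Hence $p_n\to0$ along a subsequence, to which we now restrict $n$.

Partition $D$ into $O(e^{d\beta an})$ Borel cells of diameter at most $e^{-\beta an}$. Let $\zeta_n$ be the partition of $SM$ according to the cell that contains the base point of $\tilde v$. Let $\eta_n$ be the partition generated by $\gamma_n$, $\zeta_n$, and $f^{-n}\zeta_n$. Then
\begin{equation}\label{e.eta}
H_\mu(\eta_n)\le H_\mu(\gamma_n)+2d\beta an+O(1).
\end{equation}

In each atom of $\eta_n$ that contains an $(n,a)$-good vector, choose one such vector $v$. For every $w$ in that atom, Lemma~\ref{l.stable} applies to $\tilde v$ and $\tilde w$ once $n$ is large. So $d(f^iv,f^iw)\le C_2e^{-an}$ for $0\le i\le n$.

We guess that $f^iw$ lies in the same atom of $\xi$ as $f^iv$. The probability of error is at most
$$
q_n=p_n+\mu(U_n),
$$
where $U_n$ is the set of points within $C_2e^{-an}$ of an atom of $\xi$ other than their own. The sets $U_n$ decrease to a subset of $\partial\xi$, so $q_n\to0$.

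By \eqref{e.fano}, $H_\mu(f^{-i}\xi\mid\eta_n)\to0$ uniformly for $0\le i<n$. Together with \eqref{e.eta}, this gives
$$
H_\mu\Big(\bigvee_{i=0}^{n-1}f^{-i}\xi\Big)\le H_\mu(\gamma_n)+2d\beta an+o(n).
$$
Thus $h_\mu(f,\xi)\le\ell+2d\beta a$. As $a$ and $\xi$ are arbitrary, $h_\mu(f)\le\ell$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.katok}]
Let $d_0$ be the distance of $g_0$ on $X$, and let $s>h_{\mathrm{vol}}(g_0)$. The series $P=\sum_{\gamma}e^{-s\,d_0(o,\gamma o)}$ converges. By concavity of the logarithm,
$$
H_\mu(\gamma_n)\le \log P+s\int d_0(o,\gamma_n(v)o)\,d\mu(v).
$$
Up to a bounded error, $d_0(o,\gamma_n(v)o)$ is at most the $g_0$-length of $c_{\tilde v}|_{[0,n]}$. By invariance, the integral of this length is $n\int|v|_{g_0}\,d\mu$. Now divide by $n$, apply Proposition~\ref{p.formula}, and let $s$ decrease to $h_{\mathrm{vol}}(g_0)$. This proves the inequality.

For the second assertion, rescale so that $g_0$ and $g=e^{2u}g_0$ have volume one. Katok \cite{Kat} showed that any metric $g$ of this form, with or without conjugate points, has $h_{\mathrm{top}}(f)\ge h_{\mathrm{vol}}(g_0)$. For the Liouville measure $\mu$ of $g$, H\"older's inequality gives
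$$
\int|v|_{g_0}\,d\mu=\int_M e^{(d-1)u}\,d\mathrm{vol}_{g_0}\le\Big(\int_M e^{du}\,d\mathrm{vol}_{g_0}\Big)^{(d-1)/d}=1.
$$
The inequality is strict unless $u$ is constant. So for non-constant $u$ we get $h_\mu(f)<h_{\mathrm{vol}}(g_0)\le h_{\mathrm{top}}(f)$.
\end{proof}

\subsection{Endpoints of typical geodesics}
From now on $\Gamma$ is Gromov hyperbolic, and $h$ and $m$ are as in Subsection~\ref{ss.hyp}. Define $e:SM\to\partial^2X$ by $e(v)=(\tilde v^-,\tilde v^+)$.

The counting argument below goes back to Bowen \cite{Bow2} and Knieper \cite{Kn}. Proposition~\ref{p.formula} lets us apply it to every measure of maximal entropy, whether or not it is carried by expansive vectors.

\begin{prop}\label{p.ac}
If $\mu$ is a measure of maximal entropy, then $e_*\mu$ is absolutely continuous with respect to $m\times m$.
\end{prop}

\begin{proof}
Otherwise there is a compact set $K\subset\partial^2X$ with $(m\times m)(K)=0$ and $p=\mu(e^{-1}K)>0$. Put
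$$
P_n=\{(\gamma_{-n}(v),\gamma_n(v)):\ e(v)\in K\}\subset\Gamma\times\Gamma .
$$
To each $(\gamma,\gamma')\in P_n$ we associate the box $\mathcal O_r(\gamma o)\times\mathcal O_r(\gamma'o)$, where $r$ is a large constant. These boxes have the following properties.
\begin{itemize}
\item Each box meets $K$. Indeed, a ray from $o$ to $\tilde v^{\pm}$ stays uniformly close to the corresponding half of $c_{\tilde v}$, so the box contains $e(v)$.
\item Their diameters tend to zero uniformly as $n\to\infty$.
\item Each box has measure at least $c'e^{-2hn}$ for a constant $c'>0$, by \eqref{e.cocycle} and Theorem~\ref{t.ps}.
\item A point lies in a bounded number of boxes. Indeed, it determines $\gamma o$ and $\gamma'o$ up to a bounded distance.
\end{itemize}
The $(m\times m)$-measure of small neighborhoods of $K$ tends to zero. It follows that $\#P_n=\theta_ne^{2hn}$ with $\theta_n\to0$.

By \eqref{e.cocycle}, $\gamma_{2n}\circ f^{-n}=\gamma_{-n}^{-1}\gamma_n$. This function takes at most $\#P_n$ values on $e^{-1}K$, and $O(e^{2hn})$ values in all. Conditioning on $e^{-1}K$ and its complement gives
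$$
H_\mu(\gamma_{2n})\le 2hn+p\log\theta_n+O(1).
$$
The right side is less than $2hn$ for large $n$. On the other hand, Proposition~\ref{p.formula} and Manning's inequality give
$$
H_\mu(\gamma_{2n})\ge2n\,h_\mu(f)\ge2hn
$$
for all $n$. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem~B}
A measure of maximal entropy exists by Corollary~\ref{c.symbolic}. Let $Y\subset\partial^2X$ be the set of pairs joined by a single geodesic, so that $\mathcal E=e^{-1}(Y)$. The set $Y$ is $\Gamma$-invariant. It is Borel, since its complement is $\sigma$-compact.

\begin{lem}\label{l.unique}
If $(m\times m)(Y)>0$, then the measure of maximal entropy is unique.
\end{lem}

\begin{proof}
By ergodicity, $Y$ has full measure in $\partial^2X$. By Proposition~\ref{p.ac}, every measure of maximal entropy is then carried by $\mathcal E$.

Almost every ergodic component of a measure of maximal entropy has maximal entropy. So if uniqueness fails, there are two distinct ergodic ones, $\mu_1$ and $\mu_2$. They are carried by disjoint flow-invariant Borel sets $G_1,G_2\subset\mathcal E$. Choose compact sets $K_i\subset G_i$ with $\mu_i(K_i)>0$, and let $Z_i$ be the set of pairs of endpoints of all lifts of vectors in $K_i$.

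The sets $Z_i$ are $\sigma$-compact and $\Gamma$-invariant. They are disjoint, because expansive vectors with the same endpoints lie on the same orbit. Both have positive $(m\times m)$-measure by Proposition~\ref{p.ac}. This contradicts ergodicity.
\end{proof}

\begin{lem}\label{l.pesin}
Suppose that rays diverge. Let $\mu$ be an ergodic measure of the flow with no zero exponent other than that of the flow direction. Then $\mu(\mathcal E)=1$.
\end{lem}

\begin{proof}
The derivative of the flow is symplectic in the transverse directions, so $\mu$ has $d-1$ negative and $d-1$ positive exponents. By the stable manifold theorem \cite{BP}, a lift $v$ of almost every vector has local weak stable and weak unstable manifolds $W^s$ and $W^u$. These are $C^1$ open disks of dimension $d$, transverse at $v$. After shrinking them, they meet only along the orbit of $v$.

Every $w\in W^s$ has $w^+=v^+$. Since rays diverge, at most one vector with this endpoint is based at any given point. So the projection of $W^s$ to $X$ is injective, and its image is open by invariance of domain. Consequently, every $w$ with $w^+=v^+$ that is based close enough to $c_v(0)$ belongs to $W^s$. The same holds for $W^u$ and $v^-$. We conclude that
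\begin{equation}\label{e.isolated}
\text{no other geodesic from $v^-$ to $v^+$ passes close to $c_v(0)$.}
\end{equation}

Suppose that there is a second geodesic $c$ from $v^-$ to $v^+$. Its distance $\rho_0$ from $c_v(0)$ is positive, and $d(c_v(t),c(t))$ is bounded. For large $T$, let $(p_s)_{s\in[0,1]}$ be the segment from $c_v(-T)$ to $c(-T)$, and let $(q_s)_{s\in[0,1]}$ be the segment from $c_v(T)$ to $c(T)$.

The geodesic segment $[p_s,q_s]$ depends continuously on $s$. By hyperbolicity of $X$, it lies in a neighborhood of $c_v$ whose radius does not depend on $T$. Its distance from $c_v(0)$ is $0$ for $s=0$ and $\rho_0$ for $s=1$. So for each $\rho\in(0,\rho_0)$, one of these segments is at distance exactly $\rho$ from $c_v(0)$.

Letting $T\to\infty$ along a subsequence, we obtain a geodesic from $v^-$ to $v^+$ at distance $\rho$ from $c_v(0)$. For small $\rho$ this contradicts \eqref{e.isolated}. Hence $v$ is expansive.
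\end{proof}

We can now treat the three cases. In case (a), Proposition~\ref{p.ac} gives $(m\times m)(Y)>0$, so Lemma~\ref{l.unique} applies. Case (c) reduces to case (a) by Lemma~\ref{l.pesin}.

In case (b), let $U\subset SX$ be a non-empty open set of expansive vectors, and take $v\in U$. Consider a sequence in $\partial^2X$ that converges to $(v^-,v^+)$, and join each of its pairs by a geodesic. These geodesics pass within a bounded distance of $c_v(0)$. Any limit of them joins $v^-$ to $v^+$, and therefore has the same image as $c_v$. So all but finitely many of them have a velocity vector in $U$, and their endpoints lie in $Y$.

Thus $Y$ contains a neighborhood of $(v^-,v^+)$. Since $m$ has full support, $(m\times m)(Y)>0$, and Lemma~\ref{l.unique} completes the proof. \qed

\end{document}
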